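\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{intropro}[introthm]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\cc}{\mathfrak c}
\newcommand{\lsw}{\lambda_{\rm SW}}
\newcommand{\red}{{\rm red}}
\newcommand{\SWH}{\mathit{SWH}}
\newcommand{\SWF}{\mathit{SWF}}
\newcommand{\BF}{\mathit{BF}}
\DeclareMathOperator{\Lef}{Lef}
\DeclareMathOperator{\tr}{tr}
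\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Pin}{Pin}

\title[A Floer spectrum and a splitting theorem]{A Floer spectrum and a splitting theorem for 4-manifolds with first Betti number one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a closed spin$^c$ 4-manifold with $b_1=1$ whose Alexander polynomial has no zeros on the unit circle. From the monopoles on its infinite cyclic cover we construct a finite equivariant spectrum with a self-map. This pair is an invariant of $X$ up to suspension and shift equivalence, and the traces of the iterates of the map are the Bauer--Furuta invariants of the finite cyclic covers of $X$. For a rational homology $S^1\times S^3$ we deduce a splitting formula for $\lsw$ of the kind found by Lin, Ruberman, and Saveliev, with a Floer homology of the cover in place of that of a rational homology sphere. Applications include a $\Pin(2)$ splitting formula modulo four and a uniform exponent for the Bauer--Furuta invariants of cyclic covers.
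\end{abstract}

\maketitle

\section{Introduction}

The invariant $\lsw$ of Mrowka, Ruberman, and Saveliev \cite{MRS} counts monopoles on a spin rational homology $S^1\times S^3$ and corrects the count by the index of an end-periodic Dirac operator. If such a manifold $X$ can be cut open along a rational homology sphere $Y$ into a cobordism $W$ from $Y$ to itself, the splitting theorem of Lin, Ruberman, and Saveliev \cite[Theorem A]{LRS} states that
\begin{equation}\label{E:LRS}
\lsw(X)+h(Y)=-\Lef\big(W_*:HM^{\red}(Y)\to HM^{\red}(Y)\big).
\end{equation}
Here $h$ is the Fr{\o}yshov invariant \cite{F} and $HM^{\red}$ is reduced monopole Floer homology \cite{KM}. The formula borrows its Floer theory from $Y$, whose existence is already ruled out by a non-trivial Alexander polynomial. In this paper we attach a Floer homotopy type to the infinite cyclic cover of $X$ instead. With its help we lift \eqref{E:LRS} to an identity in equivariant stable homotopy, valid for any second Betti number and any spin$^c$ structure.

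Throughout, $X$ is a smooth closed connected oriented 4-manifold with $b_1(X)=1$, equipped with a spin$^c$ structure and a generator of $H^1(X;\Z)$. A \emph{cross-section} is a connected oriented hypersurface dual to this generator. We write $\tilde X$ and $X_n$ for the infinite and the $n$-fold cyclic covers, with the pulled back structures. The group $G$ is the circle $\T$ of constant gauge transformations; for a spin structure one may also take $G=\Pin(2)$.

Call $X$ \emph{admissible} if $H^1(X;\C_z)=0$ for all $z\ne1$ on the unit circle, where $\C_z$ is the flat line bundle associated with $\tilde X$ and the character $z$. Equivalently, the Alexander polynomial of $H_1(\tilde X;\Q)$ has no zeros on the unit circle. This condition, familiar from instanton theory \cite{FO}, depends only on $\pi_1(X)$. It holds if some cross-section is a rational homology sphere, and it holds if $\pi_1(X)=\Z$. It also holds for many manifolds with no rational homology sphere cross-section, such as the result of surgery on the spun figure-eight knot.

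\begin{introthm}\label{T:main}
For admissible $X$, the Seiberg--Witten equations on $\tilde X$ determine a finite $G$-spectrum $Z$ and a stable map $\Psi:\Sigma^{\xi}Z\to Z$, where $\xi=\ind\D^+(X)-H^+(X)$, with the following properties.
\begin{enumerate}
\item Up to suspension and shift equivalence, $(Z,\Psi)$ depends only on $X$, its spin$^c$ structure, and the generator of $H^1(X;\Z)$.
\item For every $n\ge1$, the $G$-equivariant Bauer--Furuta invariant of $X_n$ is
\begin{equation}\label{E:main}
\BF(X_n)\;=\;\tr(z\Psi^n)\,:\;S^1_+\wedge S^{n\xi}\longrightarrow S^0 .
\end{equation}
\item If a cross-section $Y$ is a rational homology sphere, then $(Z,\Psi)$ is equivalent in the sense of (1) to Manolescu's spectrum $\SWF(Y)$ with the map induced by the cobordism $W$.
\end{enumerate}
\end{introthm}

On the left of \eqref{E:main}, $S^1$ is the Picard circle of $X_n$, over which the index bundle is trivialized by cutting $X_n$ open. On the right, $z\in S^1$ acts on $Z$ as an element of $\T$. Traces and shift equivalence are reviewed in Section \ref{S:prelim}.

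When $X$ is a spin rational homology $S^1\times S^3$, we have $\xi=0$ and the suspension can be fixed. The direct limit
\[
\SWH_*(\tilde X)=\varinjlim\big(\tilde H^{\T}_*(Z;\Q),\Psi_*\big)
\]
is then a graded $\Q[U]$-module with an automorphism $\Psi_*$, and both are invariants of $X$. The module contains an infinite $U$-tower. We denote its lowest degree by $-2h(X)$ and the finite dimensional quotient by $\SWH^{\red}(\tilde X)$.

\begin{introthm}\label{T:lsw}
Let $X$ be an admissible spin rational homology $S^1\times S^3$. Then, for every $n\ge1$,
\[
\lsw(X_n)+h(X)=-\Lef\big(\Psi_*^n:\SWH^{\red}(\tilde X)\to\SWH^{\red}(\tilde X)\big).
\]
In particular, the sequence $\lsw(X_n)$ satisfies a linear recurrence.
\end{introthm}

Suppose that a cross-section $Y$ is a rational homology sphere. By Theorem \ref{T:main}(3) and the graded isomorphism between $\tilde H^{\T}_*(\SWF(Y))$ and monopole Floer homology \cite{LM}, we have $h(X)=h(Y)$, and Theorem \ref{T:lsw} becomes \eqref{E:LRS} with the cobordism map taken in Manolescu's theory. We do not identify this map with that of \cite{KM}, although a comparison of the two formulas shows that their iterates have the same Lefschetz numbers.

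Numerical Lefschetz formulas for $b^+>1$ are due to Fr{\o}yshov \cite[Theorem 7]{F} and, in Heegaard Floer theory, to Zemke \cite{Ze}; see also Kuhrman \cite{Ku} for Miyazawa's invariant. Levine and Ruberman \cite{LR} defined a Heegaard Floer correction term for any homology $S^1\times S^3$, which we do not compare with $h(X)$. Bauer--Furuta invariants were glued along separating hypersurfaces in \cite{M2,KLS}, and Floer spectra of 3-manifolds with $b_1>0$ are studied in \cite{KLS,SS}. Monopoles on manifolds with a periodic end of positive scalar curvature were used by J.~Lin \cite{Lin} and by Konno and Taniguchi \cite{KT}.

\subsection{An outline of the proof}
Cut $X$ open along any cross-section. A monopole on $\tilde X$ is then a bi-infinite sequence of monopoles on $W$ with matching boundary values, so it is an orbit of a discrete dynamical system generated by a correspondence. Admissibility makes the set of bounded orbits compact. We prove this with the Fourier transform, following Taubes \cite{T}. After finite dimensional approximation the set of bounded orbits has a Conley index, and this index is $(Z,\Psi)$. Monopoles on $X_n$ are orbits which have period $n$ up to a constant gauge transformation, and \eqref{E:main} is the Lefschetz theorem for these orbits. Neither the construction nor \eqref{E:main} uses a flow on the cross-section.

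The dynamical part adapts known ideas: Easton's windows \cite{E}, attractors of closed relations \cite{McG}, the Conley index of multivalued maps \cite{KaM,BM}, and its formulation by shift equivalence \cite{Sz,FR}. The analytic part owes much to Manolescu \cite{M1,M2} and Khandhawit \cite{Kh}, in particular the deformation of matching conditions into spectral boundary conditions.

\subsection{Applications}
For $X$ as in Theorem \ref{T:lsw}, the $\Pin(2)$-equivariant homology of $Z$ with $\Z/2$ coefficients gives invariants $\alpha(X)$, $\beta(X)$, $\gamma(X)$ and a reduced group $\SWH^{\red}_{\Pin(2)}(\tilde X)$. If a cross-section $Y$ is a rational homology sphere, the three numbers are Manolescu's invariants \cite{M3} of $Y$. They enter a second splitting formula.

\begin{introthm}\label{T:pin}
For an admissible spin rational homology $S^1\times S^3$,
\[
\lsw(X_2)\equiv\alpha(X)-\beta(X)+\gamma(X)+2\Tr\big(\Psi_*\,\big|\,\SWH^{\red}_{\Pin(2)}(\tilde X)\big)\pmod{4\Z}.
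\]
\end{introthm}

The next application rests on the finiteness of $Z$. It is an analogue for cyclic covers of the nilpotence results for connected sums in \cite{FKM}. Here $G=\T$.

\begin{introcor}\label{C:exp}
Let $X$ be admissible, with $b^+(X)>0$ and with Seiberg--Witten moduli space of non-zero expected dimension. Then there is an integer $N>0$ such that $N\cdot\BF(X_n)=0$ for all large $n$. If a cross-section $Y$ is a rational homology sphere and $\tilde H_*(\SWF(Y);\Z)$ is torsion-free, one can take $N=1$.
\end{introcor}

One would like to have Theorem \ref{T:main} for all $X$ with $b_1=1$, but this is false.

\begin{intropro}\label{P:sharp}
Let $X$ be a spin rational homology $S^1\times S^3$ whose Alexander polynomial vanishes at a root of unity. Then no self-map of a finite $\T$-spectrum satisfies \eqref{E:main} for all $n$.
\end{intropro}

We do not know what happens when the Alexander polynomial has zeros on the unit circle none of which is a root of unity.

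\subsection{Organization of the paper}
Section \ref{S:prelim} contains the definitions. The results above are proved in Sections \ref{S:main}--\ref{S:app}, on the basis of technical statements established afterwards. These concern the index of a correspondence (Section \ref{S:index}), compactness (Section \ref{S:compact}), gluing (Section \ref{S:glue}), and the comparison with Manolescu's spectrum (Section \ref{S:qhs}).

\section{Preliminaries}\label{S:prelim}

All sets and maps are $G$-invariant or $G$-equivariant where this makes sense. Representations are sums of copies of $\R$ and $\C$ if $G=\T$, and of $\tilde\R$ and $\mathbb H$ if $G=\Pin(2)$. The group $G$ acts on the parameter circle $S^1=\T$ by conjugation.

\subsection{Traces and degrees}
A finite $G$-spectrum $Z$ has a dual $Z^*$. The \emph{trace} of a map $A\wedge Z\to Z$ is the composite of its adjoint $A\to Z\wedge Z^*$ with the evaluation to $S^0$. Traces are multiplicative under smash products and additive for maps preserving a subcomplex; see \cite[III.7]{LMS} and \cite{GPS}.

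Maps $\Psi:\Sigma^\xi Z\to Z$ and $\Psi':\Sigma^\xi Z'\to Z'$ are \emph{shift equivalent} if there are $u:\Sigma^{i\xi}Z\to Z'$ and $v:\Sigma^{j\xi}Z'\to Z$ with
\[
u\Psi=\Psi'u,\qquad v\Psi'=\Psi v,\qquad vu=\Psi^{i+j},\qquad uv=\Psi'^{\,i+j}.
\]
The virtual representation $\xi$ is given only up to isomorphism, so $\Psi$ is considered up to linear automorphisms of $\xi$. For $G=\T$ this is the usual sign ambiguity.

By a \emph{Fredholm map} of Hilbert representations we mean $F=D+Q:E\to E'$, where $D$ is linear Fredholm and $Q$ is compact, that is, continuous and carrying bounded sets to precompact sets. Such a map is proper on closed bounded sets. Its finite dimensional approximations are the maps $F_q=D+qQ:U\to U'$, where $q$ projects onto a large finite dimensional subspace $U'$ transverse to $\im D$, and $U=D^{-1}(U')$. If $F$ has no zeros on the boundary of a closed bounded set, they define a \emph{degree} $S^{\ind D}\to S^0$. The same applies to families. The invariant $\BF$ is the degree of the monopole map over the Picard torus on a large ball \cite{BF}.

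The degree is homotopy invariant; in a deformation we require $D$ to be norm continuous and $Q$ to be jointly compact. It is also invariant under \emph{reduction}: if a closed subspace $E_0'$ contains the values of $Q$ and $E_0'+\im D=E'$, one may replace $F$ by its restriction $D^{-1}(E'_0)\to E'_0$, because the two maps have common approximations.

\subsection{Correspondences}
Let $V_0,V_1$ be finite dimensional representations. A \emph{correspondence} $\cc=(F,r_-,r_+)$ from $V_0$ to $V_1$ consists of a Fredholm map $F=D+Q:E\to E'$ and compact maps $r_-:E\to V_0$ and $r_+:E\to V_1$. The composite $\cc_2\cc_1$ has Fredholm map $(F_1x_1,F_2x_2,r_+x_1-r_-x_2)$ and boundary maps $r_-x_1$ and $r_+x_2$.

If $V_0=V_1=V$, a \emph{chain} is a sequence of zeros $x_i$ of $F$ with $r_+x_i=r_-x_{i+1}$. It is \emph{complete} if it is indexed by $\Z$. A closed bounded set $K\subset E$ is \emph{isolating} if all complete chains in $K$ lie in $\inte K$. The following theorem is proved in Section \ref{S:index}.

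\begin{thm}\label{T:index}
A correspondence from $V$ to itself with an isolating set $K$ has an \emph{index} $(I,\Psi)$. Here $I$ is a finite based $G$-CW complex, free away from $I^\T$, and $\Psi:\Sigma^{\ind D-V}I\to I$ is a stable map. The index has the following properties.
\begin{enumerate}
\item[(a)] Up to shift equivalence it depends only on $\cc$ and the complete chains in $K$. It is unchanged by reductions, and by deformations $(\cc_s,K_s)$ for which $\bigcup K_s\times\{s\}$ is closed and bounded and contains all complete chains in the sets $K_s$ in its interior.
\item[(b)] The trace $\tr(z\Psi^n)$ is the degree on $K^n$ of the family
\[
(Fx_1,\dots,Fx_n,\;r_+x_1-r_-x_2,\dots,r_+x_{n-1}-r_-x_n,\;zr_+x_n-r_-x_1).
\]
\item[(c)] Let $\cc_1$ go from $V$ to $V'$ and $\cc_2$ from $V'$ to $V$, and let $K_1\times K_2$ be isolating for $\cc_2\cc_1$. Then $\cc_2\cc_1$ and $\cc_1\cc_2$ have indices $(I,\Psi_2\Psi_1)$ and $(I',\Psi_1\Psi_2)$, where $\Psi_1:\Sigma^{\ind D_1-V}I\to I'$ and $\Psi_2:\Sigma^{\ind D_2-V'}I'\to I$.
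\item[(d)] Suppose $F=(F_0,f^-,f^+)$, where $f^\pm$ take values in finite dimensional $V^\pm$. Then the correspondence $(F_0,\,(r_-,0,f^+),\,(r_+,f^-,0))$ on $V\oplus V^-\oplus V^+$ has index $\Sigma^{V^-}(I,\Psi)$.
\item[(e)] The restriction of $(I,\Psi)$ to $\T$-fixed points is the index of the fixed part of $\cc$. If $V=0$, the index is $S^0$ with the degree of $F$ as its self-map.
\end{enumerate}
\end{thm}

\subsection{The Seiberg--Witten equations on a cobordism}\label{S:SW}
Fix $k=5$. Let $Y$ be a closed connected Riemannian spin$^c$ 3-manifold with a reference connection. On spin manifolds we always use spin connections. Let $\V=\V(Y)$ be the $L^2_{k-1/2}$ space of pairs consisting of a coclosed imaginary 1-form and a spinor, with norm defined by the operator $l=(*d,\D)$. Let $\pi^+$, $\pi^-$, and $p=p_\lambda$ be the spectral projections of $l$ for $(0,\infty)$, $(-\infty,0]$, and $[-\lambda,\lambda]$. Put $V=p\V$.

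A \emph{system} from $Y$ to $Y'$ consists of a map $F=D+Q:\E\to\U$ of Hilbert representations and maps $r_-:\E\to\V(Y)$ and $r_+:\E\to\V(Y')$, such that $D$ and $r_\pm$ are bounded linear, $Q$ is compact, and
\begin{enumerate}
\item[(S1)] the operator $(D,\pi^-r_+,\pi^+r_-)$ is Fredholm;
\item[(S2)] each of $\pi^+r_+$ and $\pi^-r_-$ has the form $PD+P'$ with $P$ bounded and $P'$ compact.
\end{enumerate}
In a family of systems, $P$ and $P'$ are to vary continuously.

Let $W$ be a connected cobordism from $Y$ to $Y'$, with a metric and a reference connection $A_0$ that are products near the boundary. Put
\[
\E=\big(L^2_k(W;iT^*W)/dL^2_{k+1}\big)\oplus L^2_k(W;S^+),\qquad \U=L^2_{k-1}(W;i\Lambda^+\oplus S^-).
\]
Let $r_\pm(a,\phi)$ consist of the coclosed part of the pullback of $a$ and the restriction of $\phi$. A \emph{slice} is a bounded linear choice $\iota a$ of representatives modulo exact forms, with coclosed pullbacks to $\partial W$. Slices form a convex set, which contains the double Coulomb gauge of \cite[Proposition 1]{Kh}. Define
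\[
F(a,\phi)=\big(d^+a+\tfrac12F^+_{A_0^t}-\rho^{-1}(\phi\phi^*)_0,\ \D^+\phi+\iota a\cdot\phi\big),\qquad D=(d^+,\D^+).
\]

\begin{lem}
These data form a system.
\end{lem}

\begin{proof}
The map $Q$ is compact by Sobolev multiplication, and (S1) is \cite[Proposition 2]{Kh}. On a collar $[-\delta,0]\times Y'$ let $u(t)$ be defined from $x|_{\{t\}\times Y'}$ in the same way as $r_+x$. Then $\dot u+lu$ is a projection of $Dx$. For a cut-off function with $\chi(-\delta)=0$ and $\chi(0)=1$,
\[
\pi^+r_+x=\int_{-\delta}^0e^{tl}\pi^+\big(\chi\,(\dot u+lu)+\dot\chi\,u\big)\,dt .
\]
By the Cauchy--Schwarz inequality on each eigenspace, the integral is a bounded operator from $L^2([-\delta,0];L^2_{k-1})$ to $L^2_{k-1/2}$. The map $x\mapsto\dot\chi u$ into the former space is compact. This proves (S2) for $r_+$, and $r_-$ is treated in the same way.
\end{proof}

A \emph{damping} is a function $\theta$ of $l$ with values in $[0,1]$. It defines a matching condition
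\[
\mu_\theta(v,v')=\pi^-(v-\theta v')+\pi^+(\theta v-v'),
\]
and $\mu_1(v,v')=v-v'$. Couple finitely many systems along some pairs of ends by operators $\mu_\theta(r_+x,r_-x')$, and impose the conditions of (S1) at the other ends. The resulting linear operator is Fredholm: by (S2), it differs from the sum of the operators in (S1) by a compact term and an invertible triangular factor. In particular, the composite of two systems, defined as for correspondences, is a system.

A system gives correspondences
\[
\cc_\lambda=\big((F,\,(1-p)\pi^-r_+,\,(1-p)\pi^+r_-),\ pr_-,\ pr_+\big).
\]
If $Y'=Y$, a \emph{$\theta$-chain} is a sequence of zeros of $F$ with $\mu_\theta(r_+x_i,r_-x_{i+1})=0$. The complete $p$-chains are precisely the complete chains of $\cc_\lambda$. We call the system \emph{bounded by $R_0$} if every complete $1$-chain with $\sup\|x_i\|<\infty$ satisfies $\|x_i\|\le R_0$.

\subsection{The invariant $\lsw$}\label{S:lswdef}
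Let $X$ be a spin rational homology $S^1\times S^3$ and $Y$ any cross-section, with a metric whose Dirac operator is invertible. Put
\[
w=w(Y)=\ind_\C\D^+(P)+\tfrac18\sign P,
\]
where $P$ is a compact spin manifold bounding $Y$, with a cylindrical end attached. By \cite[Theorem 10.3 and Lemma 6.4]{LRS}, the metric extends over $W$ so that $(\D^+,\pi^-r_+,\pi^+r_-)$ is invertible. By \cite[Theorem 6.1]{LRS}, once a sufficiently long neck is inserted along $Y$, the end-periodic correction term in $\lsw(X)$ equals $w$. These results do not require $b_1(Y)=0$.

If $X$ is admissible, each $X_n$ is again a rational homology $S^1\times S^3$, and it defines the same end-periodic manifold. For the metric just described we therefore have
\begin{equation}\label{E:lsw}
\lsw(X_n)=\#\M(X_n)-w,
\end{equation}
where $\#\M$ counts irreducible monopoles for a small generic perturbation \cite[Section 2.1]{LRS}.

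\section{Proof of Theorem \ref{T:main}}\label{S:main}

\subsection{Three technical results}
Let $X$ be admissible and let $W$ be obtained by cutting it along a cross-section $Y$. A cross-section $Y'$ disjoint from $Y$ splits $W$ into connected cobordisms $W_1$ from $Y$ to $Y'$ and $W_2$ from $Y'$ to $Y$. The first two propositions are proved in Section \ref{S:compact} and the third in Section \ref{S:glue}.

\begin{pro}\label{P:bound}
The system of $W$ and the composite of the systems of $W_1$ and $W_2$ are bounded. The bound is uniform over compact families of metrics, reference connections, and slices.
\end{pro}

\begin{pro}\label{P:isol}
Consider a compact family of systems bounded by $R_0$, and let $R_0<R'\le R$. If $\lambda$ is large and $\theta$ is any damping with $\theta p=p$, then every complete $\theta$-chain with $\|x_i\|\le R$ satisfies $\|x_i\|<R'$. The same holds for chains alternating between two systems whose composite is bounded by $R_0$.
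\end{pro}

For $z\in S^1$ define a Fredholm map on $\E^n$ by
\[
\F_\theta(z,x)=\big(Fx_1,\dots,Fx_n,\ \mu_\theta(r_+x_1,r_-x_2),\dots,\mu_\theta(r_+x_{n-1},r_-x_n),\ \mu_\theta(zr_+x_n,r_-x_1)\big).
\]
Its zeros extend to complete $\theta$-chains by the rule $x_{i+n}=z^{-1}x_i$.

\begin{pro}\label{P:glue}
The composite of the systems of $W_1$ and $W_2$ can be turned into the system of $W$ by reductions and deformations through uniformly bounded systems. The family $\F_1$ can be turned into the monopole map of $X_n$ by reductions and deformations with bounded zero set. The deformations change only the nonlinear terms.
\end{pro}

\subsection{The proof}
For a bounded system, $R>R_0$, and large $\lambda$, the ball of radius $R$ is isolating for $\cc_\lambda$ by Proposition \ref{P:isol}. We call the resulting $(I,\Psi)$ the index of the system. For the system of $W$ we let $Z$ be the suspension spectrum of $I$.

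\medskip\noindent\textbf{Step 1: the approximation.}
By Proposition \ref{P:isol}, two radii give the same complete chains once $\lambda$ is large. Let $\lambda<\lambda'$ be large, with projections $p$ and $p'$, and put $\theta=p+s(p'-p)$ for $0\le s\le1$. Deform $\cc_{\lambda'}$ by replacing its boundary maps with
\[
(\theta\pi^-+\pi^+)p'r_-\qquad\text{and}\qquad(\pi^-+\theta\pi^+)p'r_+ .
\]
The complete chains are then the complete $\theta$-chains, so the ball remains isolating. At $s=0$ we are in the situation of Theorem \ref{T:index}(d), with $f^-=(p'-p)\pi^-r_+$ and $f^+=(p'-p)\pi^+r_-$. Hence passing from $\lambda$ to $\lambda'$ suspends the index by $(p'-p)\pi^-\V$.

\medskip\noindent\textbf{Step 2: the data on $W$.}
By Proposition \ref{P:isol} and Theorem \ref{T:index}(a), the index is unchanged by reductions and by deformations through uniformly bounded systems. By Proposition \ref{P:bound}, it is therefore independent of the slice, and of the metric and reference connection as long as these are fixed on $Y$.

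\medskip\noindent\textbf{Step 3: disjoint cross-sections.}
Let $Y$ and $Y'$ be disjoint, with arbitrary metrics and reference connections. By Proposition \ref{P:glue}, the index of $W$ is that of the composite system. In its correspondence, replace the matching condition $\mu_1$ along $Y'$ by $\mu_\theta$ with
\begin{equation}\label{E:theta}
\theta=p+s(1-p),\qquad 0\le s\le1 .
\end{equation}
The product of the two balls stays isolating by Proposition \ref{P:isol}. At $s=0$ we obtain the composite $\cc_2\cc_1$ of the correspondences of $W_1$ and $W_2$. In the same way, the index defined by $Y'$ is that of $\cc_1\cc_2$. By Theorem \ref{T:index}(c), the latter is shift equivalent to the suspension of the former by
\begin{equation}\label{E:shift}
\ind\big((D,\pi^-r_+,\pi^+r_-)\text{ on }W_1\big)+\pi^-V'-\pi^-V .
\end{equation}
Taking $Y'$ parallel to $Y$ proves independence of the metric and reference connection on $Y$.

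\medskip\noindent\textbf{Step 4: arbitrary cross-sections.}
By Gay and Kirby \cite[Theorems 1.3 and 1.4]{GK}, every cross-section is a regular fiber of a Morse function $X\to S^1$ with connected fibers and no local extrema. Moreover, two homotopic such functions are joined by a generic homotopy with connected fibers. A regular value persists for nearby times. Any two cross-sections are thus joined by a finite sequence of cross-sections in which neighbors are isotopic or disjoint. An isotopy transports all the data, so Step 3 proves part (1).

\medskip\noindent\textbf{Step 5: the trace.}
By Proposition \ref{P:glue}, $\BF(X_n)$ is the degree of $\F_1$. Along the path \eqref{E:theta}, the family $\F_\theta$ has no zeros on the boundary of the product of $n$ balls, by Proposition \ref{P:isol}. The family $\F_p$ becomes the family in Theorem \ref{T:index}(b) for $\cc_\lambda$ after we remove the signs in front of the components $(1-p)\pi^+r_-x_i$ and the factor $z$ in front of $(1-p)\pi^-r_+x_n$. These operations identify the index bundle with the constant bundle $n\xi$, where $\xi$ is the degree shift of $\Psi$, and they prove \eqref{E:main}. For $n=1$ they show that $\xi=\ind\D^+(X)-H^+(X)$.

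Part (3) is proved in Section \ref{S:qhs}. \qed

\section{Proof of Theorem \ref{T:lsw}}\label{S:B}

Let $X$ be an admissible spin rational homology $S^1\times S^3$, so that $\xi=0$. On cross-sections we use only metrics with invertible Dirac operator.

\subsection{The Floer homology of $\tilde X$}\label{S:norm}
The $\T$-fixed part of $\cc_\lambda$ is linear. Since a ball is isolating, it has no non-zero bounded complete chains. If $E_0$ is the space of its zeros, then $p(r_+-zr_-):E_0\otimes\C\to V^\T\otimes\C$ is consequently injective for $|z|=1$. As $\xi=0$, a dimension count shows that these maps are isomorphisms and that the linear Fredholm map is onto. We reduce to $E_0$.

The normal form of a regular matrix pencil now gives an identification $E_0\cong V^\T=V^s\oplus V^u$ in which $pr_-=1\oplus A^u$ and $pr_+=A^s\oplus1$, where $A^s$ and $A^u$ have spectral radius less than one. Deform $A^s$ and $A^u$ linearly to zero. By Theorem \ref{T:index}(a), (d), and (e), the pair $(I^\T,\Psi)$ is shift equivalent to $S^{V^u}$ with a linear automorphism. We fix the sign of $\Psi$ so that this automorphism has degree one.

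Let $m$ be the complex dimension of the spinor part of $\pi^-V$. We normalize the spectrum by
\[
Z=\Sigma^{-V^u-(m+w)\C}I,
\]
where the rational desuspension is a formal shift of grading, as in \cite{M1}. The equivalences of Section \ref{S:main} then involve no suspension. Indeed, the real part of the suspension is determined by the fixed sphere. The complex part is the change of $m$ in Step 1. In Step 3 it is the change of $m+w$, by \eqref{E:shift}, additivity of the index, and $\sign W_1=0$.

Shift equivalences induce isomorphisms of direct limits. Hence $\SWH_*(\tilde X)$ and $\Psi_*$ are invariants of $X$. The inclusion of $I^\T$ induces a map
\begin{equation}\label{E:tower}
H_{*+2(m+w)}(B\T;\Q)\longrightarrow\SWH_*(\tilde X),
\end{equation}
which is an isomorphism in high degrees because $\T$ acts freely away from $I^\T$. Its image is the tower, with lowest degree $-2h(X)$, and its cokernel is $\SWH^{\red}(\tilde X)$. Its kernel is a $\Q[U]$-submodule and so has dimension $m+w-h(X)$. In Lefschetz numbers, the tower has even parity.

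\subsection{Two computations of the trace}
Replace $I$ by a suspension $J$ on which $\Psi$ is represented by a cellular map $f:J\to J$, and for which the fixed sphere above has even dimension. Increase $m$ by the complex dimension of the suspension. Let $\Lambda(f^n)$ be the Lefschetz number of $f^n$ on $H_*(J/\T,J^\T;\Q)$. Passing to the direct limit in the Borel homology sequence of $(J,J^\T)$ preserves exactness and traces. Therefore
\begin{equation}\label{E:Lambda}
\Lambda(f^n)=\Lef\big(\Psi^n_*\,|\,\SWH^{\red}(\tilde X)\big)-(m+w-h(X)).
\end{equation}

Take $G=\T$. Our traces lie in the ring $\{S^1_+,S^0\}^\T=\Z\oplus\pi_1^\T(S^0)$, whose second summand has square zero. A transversally cut out free orbit of zeros contributes $\pm\tau$ to a degree, where $\tau$ generates the summand $\pi^s_0(B\T_+)=\Z$ in the tom Dieck splitting of $\pi_1^\T(S^0)$ \cite[Chapter V]{LMS}.

Let $\zeta$ be the degree of $(z,v)\mapsto zv$ on the unit disk in $\C$. The map $(1-|v|^2+|v|^2z)v$ has the same boundary values. Its zeros are $v=0$, where the linearization is the identity, and one transverse free orbit. We may thus choose the sign of $\tau$ so that $\zeta=1+\tau$. Then $\zeta^j=1+j\tau$, and $\zeta$ has infinite order.

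\begin{lem}\label{L:hopf}
$\tr(zf^n)=\zeta^{-\Lambda(f^n)}$.
\end{lem}

\begin{proof}
The trace of $z$ on $S^\C$ is $\zeta$. By the cofibration $\T_+\to S^0\to S^\C$, its trace on $\T_+$ is $1-\zeta=-\tau$. Filter $J$ by the equivariant skeleta relative to $J^\T$, which are preserved by $zf^n$. On $J^\T$ the element $z$ acts trivially and the trace is the ordinary Lefschetz number, namely $1$. On a subquotient $\T_+\wedge\bigvee S^j$ the map $f^n$ is stably an integer matrix $A_j$, and it contributes $-(-1)^j\Tr(A_j)\,\tau$. The sum is $1-\Lambda(f^n)\tau$.
\end{proof}

\begin{lem}\label{L:count}
Use the metric of Section \ref{S:lswdef} and cut in the middle of a sufficiently long neck. Then $\tr(zf^n)=\pm\zeta^{\,m+\varepsilon\#\M(X_n)}$, where the sign $\varepsilon$ is independent of $X$ and $n$.
\end{lem}

\begin{proof}
The Dirac operator with spectral boundary conditions is invertible on the original cobordism. Separating variables on the two long collars, we find that a harmonic spinor satisfies
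\[
\max\big(\|\pi^+r_+\phi\|,\|\pi^-r_-\phi\|\big)\le\tfrac12\max\big(\|\pi^-r_+\phi\|,\|\pi^+r_-\phi\|\big),
\]
and that it vanishes if the right side does. So every bounded complete $\theta$-chain of harmonic spinors is zero. The spinor part of the linear part of $\F_\theta$ has index zero, and is therefore invertible for all $z$ and all dampings $\theta$. The form part does not depend on $z$, and it is invertible along \eqref{E:theta} by Proposition \ref{P:isol}.

Trivialize the index bundle of $X_n$ by the invertibility of the linear part, and add a small generic perturbation. The reducible zeros contribute $1$ to the degree and each irreducible monopole contributes $\pm\tau$. This sign and the sign in $\#\M$ are both obtained by deforming the linearization to its value at the reducible, and then using the complex orientation and the orientation of the Picard circle. They thus differ by a universal sign $\varepsilon$, and the degree is $\zeta^{\varepsilon\#\M(X_n)}$.

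In the trivialization of Step 5, this class is multiplied by the degree of the linear part of the family in Theorem \ref{T:index}(b), since the linear parts are invertible along \eqref{E:theta}. Forms contribute $\pm1$. For spinors, continue the deformation along $\theta=sp$ to $\theta=0$. Then $z$ occurs only as a factor of $p\pi^-r_+x_n$, which contributes one factor $\zeta$ for each complex dimension of $\pi^-V$. The suspension from $I$ to $J$ contributes the remaining factors of $\zeta^m$, up to sign.
\end{proof}

The two lemmas give
\begin{equation}\label{E:count}
\varepsilon\,\#\M(X_n)=-\Lambda(f^n)-m,
\end{equation}
and by \eqref{E:Lambda} this equals $w-h(X)-\Lef(\Psi_*^n\,|\,\SWH^{\red}(\tilde X))$. To find $\varepsilon$, take $X=S^1\times S^3$ and a Berger metric on $S^3$ with $w\ne0$; such metrics exist by Hitchin's computation of the Dirac spectrum \cite{H}. Here $h(X)$ and $\SWH^{\red}$ vanish by Theorem \ref{T:main}(3), so $\varepsilon\#\M=w$. Also $\#\M=w$, because $\lsw(S^1\times S^3)=0$. Hence $\varepsilon=1$, and \eqref{E:lsw} completes the proof of Theorem \ref{T:lsw}. \qed

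\section{Proofs of the applications}\label{S:app}

Repeat Section \ref{S:norm} with $G=\Pin(2)$ and $\Z/2$ coefficients. The source of \eqref{E:tower} becomes a shift of $H_*(BG;\Z/2)$, which consists of three towers of period four starting in degrees $0,1,2$. Following \cite{M3}, we write $2\alpha(X)$, $2\beta(X)+1$, and $2\gamma(X)+2$ for the lowest degrees of their images. The cokernel is $\SWH^{\red}_{\Pin(2)}(\tilde X)$.

\begin{proof}[Proof of Theorem \ref{T:pin}]
The kernels on the three towers have dimensions $\frac12(\alpha+m+w)$, $\frac12(\beta+m+w)$, and $\frac12(\gamma+m+w)$. Let $\Lambda'$ be the Lefschetz number of $f$ on $(J/G,J^\T/G)$. As in \eqref{E:Lambda},
\[
\Lambda'\equiv\Tr\big(\Psi_*\,|\,\SWH^{\red}_{\Pin(2)}(\tilde X)\big)+\tfrac12(\alpha-\beta+\gamma+m+w)\pmod 2 .
\]
The cellular chains of $(J/\T,J^\T)$ are free over $\Z[G/\T]=\Z[j]/(j^2-1)$. In each degree $f$ acts by a matrix $A+Bj$ with $A,B$ integral. This contributes $\pm\Tr(A+B)$ to $\Lambda'$ and $\pm2\Tr(A^2+B^2)$ to $\Lambda(f^2)$. Hence $-\Lambda(f^2)\equiv2\Lambda'\pmod 4$. Finally, $\lsw(X_2)=-\Lambda(f^2)-m-w$ by \eqref{E:lsw} and \eqref{E:count}.
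\end{proof}

\begin{proof}[Proof of Corollary \ref{C:exp}]
The expected dimension is $d=\dim\xi$. For a closed subgroup $H\subset\T$, the geometric fixed point map of $\Psi$ is a self-map of a finite spectrum. It shifts degree by $d$ if $H$ is trivial and by $-b^+(X)$ otherwise, so it is nilpotent on rational homology. The rationalized telescope of $\Psi$ therefore has trivial geometric fixed points for all $H$, and is contractible. Since $Z$ is finite, $N\Psi^j=0$ for some $N,j>0$, and \eqref{E:main} gives the first claim.

If $\tilde H_*(Z;\Z)$ is torsion-free, then $MU_*(Z)$ embeds in $MU_*\otimes\tilde H_*(Z;\Q)$. A power of $\Psi$ thus vanishes on $MU_*(Z)$, and $\Psi$ is non-equivariantly nilpotent by the nilpotence theorem \cite{DHS}. The other geometric fixed point maps are nilpotent because their degree is negative. So the telescope itself is contractible and $\Psi^j=0$ for some $j$. Nilpotence is preserved by shift equivalence, so by Theorem \ref{T:main}(3) we may apply this to $\SWF(Y)$.
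\end{proof}

\begin{proof}[Proof of Proposition \ref{P:sharp}]
We have $b^+(X_n)=b_1(X_n)-1$, which is positive for some $n$. For such $n$, the two sides of \eqref{E:main} have the same degree only after the left side is integrated over the additional circles of the Picard torus. We show that the formula fails even then.

Restrict it to $\T$-fixed points and $z=1$. The right side becomes the Lefschetz number $\ell_n$ of the $n$th iterate of a self-map of a finite spectrum. The monopole map becomes a linear inclusion of codimension $b^+(X_n)$. So $\ell_n=\pm1$ if $b^+(X_n)=0$, and $\ell_n=0$ otherwise. Take the least $n$ with $\ell_n=0$ and a prime $r$ dividing $n$. Since $\Tr A^r\equiv\Tr A\pmod r$ for integer matrices, we get $0=\ell_n\equiv\ell_{n/r}=\pm1\pmod r$, a contradiction.
\end{proof}

\section{The index of a correspondence}\label{S:index}

In this section we prove Theorem \ref{T:index}.

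\subsection{Windows and passages}
A \emph{window} in $V$ is a compact codimension zero submanifold with corners $M$, whose boundary is divided into an exit set $L$ and an entrance set $\bar L$ meeting along their common boundary. The spaces $M/L$ and $M/\bar L$ are dual under a map
\[
\epsilon:M/L\wedge M/\bar L\to S^V,\qquad\epsilon(v,v')=\kappa(v)-\bar\kappa(v').
\]
Here $S^V$ is a small ball with its boundary and complement collapsed. The self-maps $\kappa,\bar\kappa$ of $M$ can be taken arbitrarily close to the identity, and equal to it outside an arbitrarily thin collar of $\partial M$. See \cite[Section 2.5]{M2} and \cite[Chapter III]{LMS}.

Let $\cc$ be a correspondence from $V_0$ to $V_1$, with windows $M_0$ and $M_1$. A \emph{passage} is a compact, relatively open subset $C$ of
\begin{equation}\label{E:zeros}
\{x\mid Fx=0,\ r_-x\in M_0,\ r_+x\in M_1\}
\end{equation}
such that $r_-(C)$ misses $L_0$ and $r_+(C)$ misses $\bar L_1$.

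Choose a closed bounded neighborhood $O$ of $C$ which meets \eqref{E:zeros} only in $C$. By properness there is a $\delta>0$ with the following property: if $x\in O$ satisfies $\|Fx\|\le2\delta$, $r_-x\in M_0$, and $r_+x\in M_1$, then $x\in\inte O$, $r_-x\notin L_0$, and $r_+x\notin\bar L_1$. Take an approximation with $\|(1-q)Q\|\le\delta$ on $O$, and represent $S^{U'}$ by the $\delta$-ball. Define
\[
\psi_C:S^U\to S^{U'}\wedge M_1/L_1\wedge M_0/\bar L_0,\qquad x\mapsto(F_qx,\,r_+x,\,r_-x),
\]
for those $x\in O\cap U$ with $\|F_qx\|\le\delta$, $r_-x\in M_0$, and $r_+x\in M_1$. All other points go to the base point. On the frontier of this set we have $\|F_qx\|=\delta$, or $r_+x\in L_1$, or $r_-x\in\bar L_0$, so $\psi_C$ is continuous.

Just as for the degree, the stable class of $\psi_C$ is independent of $\delta$, $O$, and $q$, and is unchanged by reduction. Its adjoint with respect to $\epsilon$ is a stable map
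\[
\Psi_C:\Sigma^{\ind D-V_0}M_0/L_0\to M_1/L_1 .
\]

\begin{lem}\label{L:comp}
Let $C_1$ be a passage from $M_0$ to $M_1$ and $C_2$ a passage from $M_1$ to $M_2$. Then $C=\{(x_1,x_2)\in C_1\times C_2\mid r_+x_1=r_-x_2\}$ is a passage for the composite correspondence, and $\Psi_C=\Psi_{C_2}\Psi_{C_1}$.
\end{lem}

\begin{proof}
The point $r_+x_1=r_-x_2$ lies in neither $L_1$ nor $\bar L_1$, so it is interior to $M_1$. This shows that $C$ is relatively open. The map $\Psi_{C_2}\Psi_{C_1}$ is adjoint to the contraction of $\psi_{C_1}\wedge\psi_{C_2}$ by the pairing $\epsilon$ of $M_1$. For small $\delta$ and thin collars, properness shows that this contraction is the base point outside a small neighborhood of $C$. On that neighborhood $\kappa$ and $\bar\kappa$ act as the identity, so the contraction is given by the formula for $\psi_C$.
\end{proof}

\subsection{Blocks}
Let $K$ be isolating for a correspondence from $V$ to itself. Let $S$ be the compact set of terms of complete chains in $K$. A \emph{block} is a window $M$ with a passage $C$ from $M$ to itself, such that $S$ is also the set of terms of complete chains in $C$. The index is defined as $(M/L,\Psi_C)$. As in Lemma \ref{L:comp}, $r_\pm(S)\subset\inte M$, so $C$ is a neighborhood of $S$ in $F^{-1}(0)$.

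\begin{lem}\label{L:exist}
There is a block with $C=\{x\in K\mid Fx=0,\ r_\pm x\in M\}\subset\inte K$.
\end{lem}

\begin{proof}
For $A\subset V$ put $\mathcal RA=\{r_+x\mid x\in K,\ Fx=0,\ r_-x\in A\}$. The sets $A_i=\mathcal R^iV$, $i\ge1$, are compact and decreasing. Given a compact neighborhood $N_j$ of $A_j$, choose compact neighborhoods $N_i$ of $A_i$ for $i=j-1,\dots,1$ with $\mathcal RN_i\subset\inte N_{i+1}$. Then $N=N_1\cap\dots\cap N_j$ satisfies $r_\pm(S)\subset\mathcal RN\subset\inte N$. Construct $\bar A_i$ and $\bar N$ likewise with $r_+$ and $r_-$ interchanged.

Using regular values of invariant smooth functions, shrink $N$ and $\bar N$ to manifolds with transverse boundaries, keeping these inclusions. Put
\[
M=N\cap\bar N,\qquad L=N\cap\partial\bar N,\qquad\bar L=\partial N\cap\bar N .
\]
Then $S\subset C$, while $r_+(C)$ misses $\bar L$ and $r_-(C)$ misses $L$. As $j\to\infty$, the compact sets of zeros in $K$ with $r_-x\in A_j$ and $r_+x\in\bar A_j$ decrease to $S$. For large $j$ and small $N_j,\bar N_j$ we therefore have $C\subset\inte K$, and $C$ is a passage.
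\end{proof}

\begin{lem}\label{L:unique}
Any two blocks $(M,C)$ and $(M',C')$ for $S$ give shift equivalent pairs.
\end{lem}

\begin{proof}
We adapt the comparison of index pairs in \cite{Sa}. Let $\mathcal N\subset C\cap C'$ be a neighborhood of $S$ in $F^{-1}(0)$ with $r_\pm(\mathcal N)\subset\inte M\cap\inte M'$. By compactness there is a $j$ such that the middle term of every chain of length $2j-1$ in $C$, or in $C'$, lies in $\mathcal N$.

Consider the chains $(x_1,\dots,x_{3j})$ whose first $2j$ terms lie in $C$ and whose last $2j$ terms lie in $C'$. They have $x_{j+1},x_{2j}\in\mathcal N$. Hence they form a passage from $M$ to $M'$ for the $3j$-fold composite. Let $u$ be its map, and define $v$ symmetrically.

We compute composites by Lemma \ref{L:comp}. Both $u\Psi$ and $\Psi'u$ come from the chains of length $3j+1$ with first $2j+1$ terms in $C$ and last $2j+1$ terms in $C'$; in each case the one missing condition follows from the choice of $j$. Next, $vu$ comes from the chains of length $6j$ with $x_i\in C$ for $i\le2j$ and $i>4j$, and $x_i\in C'$ for $j<i\le5j$. By the choice of $j$, these are exactly the chains of length $6j$ in $C$. So $vu=\Psi^{6j}$. The other two identities follow by symmetry.
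\end{proof}

\subsection{Proof of Theorem \ref{T:index}}
(a) Only deformations remain to be treated, and we may work near a parameter $s_0$. The sets $S_s$ vary upper semicontinuously. So a small neighborhood $K'$ of $S_{s_0}$ is isolating for all nearby $s$, with the same complete chains as $K_s$. Apply Lemma \ref{L:exist} to $K'$ at $s_0$. By properness, the same window and the same formula for $C$ give a block for nearby $s$, and the maps $\psi_C$ form a homotopy.

(b) By Lemma \ref{L:comp}, $\Psi^n$ is adjoint to the map $\psi$ defined by chains of length $n$ in $C$. So $\tr(z\Psi^n)=\epsilon\circ(z\wedge1)\circ\psi$. The zeros in $K^n$ or in $C^n$ of the family in (b) extend to complete chains, and hence lie in $S^n$. As in Lemma \ref{L:comp}, the composite agrees with that family near these zeros and is the base point elsewhere. It therefore represents the degree.

(c) Carry out the proof of Lemma \ref{L:exist} for the relation on $V\sqcup V'$ defined by the zeros in $K_1\sqcup K_2$. It produces windows $M\subset V$ and $M'\subset V'$ with passages $C_1,C_2$ between them, whose two composites are blocks. Now apply Lemma \ref{L:comp}.

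(d) Let $B^\pm\subset V^\pm$ be small balls. Use the window $M\times B^-\times B^+$, adding the face $\partial B^-$ to the exit set and the face $\partial B^+$ to the entrance set. The zeros of $F_0$ in $O$ whose boundary values lie in this window form a block. Its map $\psi$ is the old one, with the coordinates $f^\pm$ moved from $S^{U'}$ into the factors $M/L\wedge S^{V^-}$ and $M/\bar L\wedge S^{V^+}$.

(e) The fixed part of a block is a block for the fixed part of $\cc$. If $V=0$, take a point as the window. \qed

\section{Compactness}\label{S:compact}

\subsection{A linear estimate}
Let $\mathcal H$ be the space of $L^2$ forms $a$ on $W$ with $da\in L^2$, modulo exact forms, with norm $\|a\|^2=\inf_f\|a-df\|^2_{L^2}+\|da\|^2_{L^2}$. By Hodge theory it coincides with the space of $L^2_1$ forms modulo exact forms. So $r_\pm:\mathcal H\to L^2_{1/2}$ are bounded, and $d$ has closed range and kernel $H^1(W)$.

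\begin{lem}\label{L:linear}
Suppose that $X$ is admissible and $\theta=1$, or that $b_1(W)=0$ and $\theta$ is any damping. There is a constant $C$, independent of $\theta$, such that every bounded sequence $(a_i)_{i\in\Z}$ in $\mathcal H$ satisfies
\[
\sup_i\|a_i\|\le C\sup_i\big(\|d^+a_i\|_{L^2}+\|\mu_\theta(r_+a_i,r_-a_{i+1})\|_{L^2_{1/2}}\big).
\]
\end{lem}

\begin{proof}
Complexify, and for $|z|=1$ put $P_za=(d^+a,\mu_\theta(r_+a,zr_-a))$. Write $|v|^2=\langle|l|v,v\rangle$. Stokes' theorem gives
\begin{equation}\label{E:stokes}
\|da\|^2_{L^2}=2\|d^+a\|^2_{L^2}+\big(|\pi^+r_-a|^2-|\pi^+r_+a|^2\big)+\big(|\pi^-r_+a|^2-|\pi^-r_-a|^2\big).
\end{equation}
Since $0\le\theta\le1$, both $|\pi^+r_-a|-|\pi^+r_+a|$ and $|\pi^-r_+a|-|\pi^-r_-a|$ are at most $|\mu_\theta(r_+a,zr_-a)|$. Hence $\|da\|_{L^2}^2\le C\|P_za\|\,\|a\|$.

We claim that $\|a\|\le C\|P_za\|$ uniformly. This is now clear if $b_1(W)=0$. If it failed for $\theta=1$, a limit would give a non-zero class $a\in H^1(W;\C)$ with $r_+a=zr_-a$ in $H^1(Y;\C)$. By the Mayer--Vietoris sequence, $a$ would be the restriction of a class in $H^1(X;\C_z)$. This group vanishes for $z\ne1$. For $z=1$ it is spanned by the dual of $Y$, which restricts to zero on $W$. This proves the claim.

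The left inverse $(P_z^*P_z)^{-1}P_z^*$ therefore has two uniformly bounded derivatives in $z$. Its Fourier series converges absolutely, with a uniform bound. Substituting the shift of sequences for $z$ gives a bounded left inverse on $\ell^\infty$ to the operator in the statement.
\end{proof}

\subsection{Proof of Proposition \ref{P:bound}}\label{S:bound}
On a manifold cut along product hypersurfaces, call $(a,\phi)$ a \emph{piecewise monopole} if it solves the equations on each piece, is $C^1$ up to the boundary of each piece, and both $\phi$ and the pullback of $a$ match along the cuts. Then $da$ has no singular part on the cuts. In a local Coulomb gauge the configuration is a weak solution, and hence is smooth.

A bounded complete $1$-chain defines a piecewise monopole on $\tilde X$ with $|\phi|$ bounded. The Weitzenb\"ock formula gives $d^*d|\phi|^2\le C|\phi|^2-C^{-1}|\phi|^4$. The Omori--Yau maximum principle then bounds $|\phi|$, and so $|d^+a|$, by constants that do not depend on the chain. By Lemma \ref{L:linear}, the restriction of $a$ to each copy of $W$ is bounded in $\mathcal H$ by such a constant.

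The curvature is thus uniformly bounded in $L^2$ on balls of a fixed radius. Elliptic bootstrapping in local Coulomb gauges bounds all covariant derivatives of the curvature and of $\phi$. On each piece, the $L^2_k$ norm of $a$ modulo exact forms is controlled by $\|da\|_{L^2_{k-1}}$ and $\inf_f\|a-df\|_{L^2}$. This bounds $\iota a$ in $L^2_k$, and then $\phi$ as well. All the constants are locally uniform in the auxiliary data. \qed

\subsection{Proof of Proposition \ref{P:isol}}
Suppose the claim fails. Then there are $\lambda_\nu\to\infty$, dampings $\theta_\nu$, and complete $\theta_\nu$-chains $x^\nu$ with $\|x^\nu_i\|\le R$ and $\|x_0^\nu\|\ge R'$. Let $x$ range over all terms of all these chains.

The vectors $Dx=-Qx$ form a precompact set. By (S2), so do the vectors $\pi^+r_+x$ and $\pi^-r_-x$. Dampings are contractions which are diagonal in a fixed basis, so together they carry a precompact set into a precompact set. The chain equations now show that the vectors $\pi^-r_+x$ and $\pi^+r_-x$ form a precompact set. By (S1), so do the terms $x$.

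Since $\theta_\nu\to1$ strongly, a diagonal subsequence converges to a bounded complete $1$-chain of some system in the family. It has $\|x_0\|\ge R'>R_0$, a contradiction. Nothing changes if the terms alternate between two systems. \qed

\section{Gluing results}\label{S:glue}

We prove both parts of Proposition \ref{P:glue} at once. Let $\hat W$ be either $W$, cut along $\Sigma=Y'$, or $X_n$, cut along the preimage $\Sigma$ of $Y$. In the second case we twist spinors by the flat bundle with transition function $z$ across one component of $\Sigma$; as $z$ varies, this runs through the Picard circle.

Let $\hat\E$ and $\hat\U$ be the source and target of the monopole map on $\hat W$. In $\hat\E$, forms are taken modulo exact forms on $W$ and modulo closed forms on $X_n$. In both cases this means modulo forms that are exact on each piece, because $Y'$ is connected and $b_1(X_n)=1$.

\medskip\noindent\textbf{Step 1.}
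The matching operator along $\Sigma$ is linear and onto, so a reduction replaces the source by its kernel $\E^c$. The target becomes the space $\U^c$ of piecewise $L^2_{k-1}$ sections. Elements of $\E^c$ are piecewise $L^2_k$ pairs $(a,\phi)$ with matching pullbacks to $\Sigma$, modulo forms that are exact on each piece. Thus $\hat\E\subset\E^c$, and $\hat\U$ is a closed subspace of $\U^c$.

\medskip\noindent\textbf{Step 2.}
The given slices choose representatives $\iota a$ for $\E^c$. Near $\Sigma$ write $\iota a=b+a_t\,dt$, and let square brackets denote jumps across $\Sigma$. By the trace theorem there is a piecewise $L^2_{k+1}$ function $f$, supported on one side near $\Sigma$ and depending linearly and boundedly on $a$, such that
\[
f|_\Sigma=0\qquad\text{and}\qquad[\partial_t^{j+1}f]=[\partial_t^ja_t],\quad 0\le j\le k-1 .
\]
The normal component of $\iota'a=\iota a-df$ then has no jumps. Deform $\iota$ linearly to $\iota'$. Complete chains continue to define piecewise monopoles, so the bounds of Section \ref{S:bound} hold throughout.

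\medskip\noindent\textbf{Step 3.}
Let $u$ consist of the tangential part of $\iota'a$ and of $\phi$, so that $[u]=0$. From the form of $D$ on a cylinder,
\begin{equation}\label{E:jump}
[\partial_t^jDx]=[\partial_t^{j+1}u]+(*d,\D)[\partial_t^ju],\qquad0\le j\le k-2 .
\end{equation}
Moreover, $[\partial^j_tQx]=0$ once the jumps of $u$ up to order $j$ vanish. Suppose that $Dx+sQx\in\hat\U$ for some $s$. By induction on $j$, the pair $(\iota'a,\phi)$ has no jumps, and so $x\in\hat\E$ and $Qx\in\hat\U$.

Taking $s=0$ shows that $D^{-1}(\hat\U)=\hat\E$ and that $\iota'$ restricts to a slice on $\hat W$. The jumps of positive order of a tangential form or a spinor can be prescribed arbitrarily. Hence \eqref{E:jump} also gives $\hat\U+\im D=\U^c$.

\medskip\noindent\textbf{Step 4.}
Let $\Pi$ be the orthogonal projection onto $\hat\U$. By Step 3, the zero set of $D+sQ+(1-s)\Pi Q$ does not depend on $s\in[0,1]$. At $s=0$ we can reduce to $\hat\E\to\hat\U$. The result is the monopole map of $\hat W$ in the slice $\iota'$. A final linear deformation, bounded as in Step 2, replaces $\iota'$ by the given slice on $W$ or by the Coulomb slice on $X_n$. \qed

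\section{Rational homology sphere cross-sections}\label{S:qhs}

It remains to prove Theorem \ref{T:main}(3). Let $b_1(Y)=0$, so that $b_1(W)=0$. We use a flat reference connection on $Y$ and the double Coulomb slice on $W$. The Seiberg--Witten flow on $\V$ has the form $\dot y+ly+c(y)=0$, where $c:\V\to\V$ is continuous and bounded on bounded sets \cite{M1}. A trajectory becomes a monopole on the cylinder when a suitable $dt$-component is added.

\subsection{Long necks}
If $l$ is invertible, a solution of $\dot y+ly=g$ on $[0,T]$ satisfies
\begin{equation}\label{E:duhamel}
y(t)=e^{-t|l|}\pi^+y(0)+e^{-(T-t)|l|}\pi^-y(T)+\int_0^T\Gamma(t-s)g(s)\,ds,
\end{equation}
where $\Gamma(t)=\pm e^{-|t||l|}\pi^\pm$ for $\pm t>0$. As an operator gaining half a derivative, $\Gamma(t)$ has norm integrable over $\R$. For a bounded solution on an infinite interval, the terms belonging to the infinite ends are absent.

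\begin{lem}\label{L:neck}
One constant $R_0$ bounds the norms of all zeros and trajectories in bounded configurations of the following kinds:
\begin{enumerate}
\item[(i)] zeros $x_i$ of $F$, $i\in\Z$, with trajectories of a common length $T\ge0$ from $r_+x_i$ to $r_-x_{i+1}$;
\item[(ii)] a zero $x$ with half-trajectories starting at $r_+x$ and ending at $r_-x$;
\item[(iii)] a trajectory defined on $\R$.
\end{enumerate}
\end{lem}

\begin{proof}
Each configuration is a piecewise monopole on a complete manifold whose geometry is bounded independently of $T$. As in Section \ref{S:bound}, the spinor is uniformly bounded. The form part $b$ of a trajectory thus solves $\dot b+lb=g$ with $g$ uniformly bounded in $L^2(Y)$, and $l$ is invertible on forms.

In case (i), formula \eqref{E:duhamel} bounds $\mu_\theta(r_+a_i,r_-a_{i+1})$ in $L^2_{1/2}$ for $\theta=e^{-T|l|}$. In case (ii) it does the same for the constant sequence and $\theta=0$. Lemma \ref{L:linear} then bounds the forms on $W$. In all three cases, \eqref{E:duhamel} now bounds $b(t)$ in $L^2_{1/2}$. By \eqref{E:stokes}, the curvature is bounded in $L^2$ on cylinders of length at most one. We conclude by bootstrapping as in Section \ref{S:bound}.
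\end{proof}

Fix $R>R_0$ and $R_1>\max(R_0,\|r_\pm\|R)$. Let $B\subset V$ be the closed ball of radius $R_1$, and let $\varphi_t$ be the flow of $-(l+pc)$ on $V$, cut off far from $B$. Let $q$ run through a sequence of finite rank projections on $\U$ converging strongly to the identity, with images $U'$. Put
\[
U=\{x\mid Dx\in U',\ (1-p)\pi^-r_+x=0,\ (1-p)\pi^+r_-x=0\},\qquad\Phi_tx=(\varphi_tpr_+x,\ \varphi_{-t}pr_-x),
\]
\[
\cc^T=(F_q,\ \varphi_{-T}pr_-,\ \varphi_Tpr_+),\qquad K_T=\{x\in U\mid\|x\|\le R,\ \Phi_{[0,T]}x\subset B^2\}.
\]

\begin{lem}\label{L:flow}
For all large $\lambda$ and $q$, the ball $B$ is an isolating neighborhood for $\varphi$. Moreover, $\|x\|<R$ and $\Phi_{[0,T]}x\subset\inte B^2$ whenever $T<\infty$ and $x$ is a term of a complete chain of $\cc^T$ in $K_T$, or $T=\infty$ and $x\in K_\infty$ is a zero of $F_q$.
\end{lem}

\begin{proof}
Take a sequence of counterexamples with $\lambda\to\infty$ and $q\to1$. Each consists of zeros $x$ and orbits $y$ of $\varphi$ in $B$, arranged as in Lemma \ref{L:neck}. Somewhere in it, $\|x\|=R$ or $\|y(t)\|=R_1$.

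As in the proof of Proposition \ref{P:isol}, the vectors $\pi^+r_+x$ and $\pi^-r_-x$ form a precompact set. Apply \eqref{E:duhamel} to the orbits; if $l$ has a kernel, first subtract the projection onto it from $l$ and add it to $c$. The two boundary terms lie in a precompact set, and the integral is bounded in $L^2_k(Y)$. So all the values $y(t)$ lie in one compact subset of $\V$. The vectors $\pi^-r_+x$ and $\pi^+r_-x$ are projections of such values. By (S1), the zeros $x$ form a precompact set too.

The orbits are uniformly Lipschitz in $L^2_{k-3/2}$, and hence equicontinuous in $\V$. Center the configurations at the place where equality holds, and pass to a locally uniform limit. We obtain a configuration as in Lemma \ref{L:neck} which contains an element of norm $R$ or $R_1$. This is impossible.
\end{proof}

For large $q$, the correspondence $\cc^0$ is obtained from $\cc_\lambda$ by a small deformation and a reduction. By Lemma \ref{L:flow} and Theorem \ref{T:index}(a), the pair $(Z,\Psi)$ is therefore the index of $(\cc^T,K_T)$ for every finite $T$.

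\subsection{Manolescu's map}
We recall its definition from \cite{M1,M2,Kh}. Choose an isolating block $M\subset\inte B$ for the maximal invariant set of $\varphi$ in $B$ \cite{CE,KLS}. This is a window such that the flow leaves $M$ transversally along $L$ and enters it transversally along $\bar L$. Up to suspension, $\SWF(Y)=M/L$.

For small $\delta$, let $A$ be the set of $x\in U$ with $\|x\|\le R$ and $\|F_qx\|\le\delta$. By \cite[Theorem 4]{M1}, there is an index pair $(N,N')$ in $B^2$ for the flow $(\varphi_t,\varphi_{-t})$ such that $\Phi_0$ maps $A$ into $N$, and the part of $A$ where $\|x\|=R$ into $N'$. In the pair constructed there, every point of $N'$ eventually leaves $B^2$; compare the tame pairs of \cite{KLS}. By compactness this happens within a bounded time.

The relative invariant of $W$ is the map $(F_q,\Phi_0):S^U\to S^{U'}\wedge N/N'$, followed by the canonical equivalence $N/N'\to M/L\wedge M/\bar L$. For large $t$, this equivalence flows a point for time $3t$, provided its orbit lies in $N\setminus N'$ during $[0,2t]$ and in $(M\setminus L)\times(M\setminus\bar L)$ during $[t,3t]$. It sends all other points to the base point \cite{Sa}. The cobordism map is the adjoint of the relative invariant with respect to $\epsilon$.

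Take $t$ larger than the escape time from $N'$, and put
\[
K'=\{x\in K_{3t}\mid\Phi_{[t,3t]}x\subset M^2\},\qquad C=K'\cap F_q^{-1}(0).
\]
For $x\in A\cap K'$ the orbit cannot meet $N'$ during $[0,2t]$, and so it stays in $N$. Hence the relative invariant is $x\mapsto(F_qx,\Phi_{3t}x)$ on $A\cap K'$, and is the base point elsewhere. It suffices to show that, for large $t$, the pair $(M,C)$ is a block for $(\cc^{3t},K_{3t})$ with this map as $\psi_C$.

For large $t$, the midpoint of any orbit segment of length $2t$ in $B$ lies in $\inte M$. So for $x\in C$ we have $\Phi_tx\in\inte M^2$, and transversality gives $\Phi_{[t,3t)}x\subset\inte M^2$. We also have $\|x\|<R$ and $\Phi_{[0,t]}x\subset\inte B^2$; otherwise a limit as $t\to\infty$ would contradict Lemma \ref{L:flow}.

Choose a small $\eta>0$ such that every orbit segment of length $\eta$ with both ends in $M$ lies in $M$. By the previous paragraph,
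\[
O=\{x\in K_{3t-\eta}\mid\Phi_{[t,3t-\eta]}x\subset M^2\}
\]
is a neighborhood of $C$, and $K'$ is the set of $x\in O$ with $\Phi_{3t}x\in M^2$. For $x\in C$, transversality shows that $\varphi_{3t}pr_+x\notin\bar L$ and $\varphi_{-3t}pr_-x\notin L$. Thus $C$ is a passage and, after decreasing $\delta$, the map $\psi_C$ is the relative invariant.

Finally, consecutive terms of a complete chain in $K_{3t}$ are joined by orbits of length $6t$ in $B$. These orbits lie in $M$ during $[t,5t]$, so the chain lies in $C$. As $C\subset K_{3t}$, the pair $(M,C)$ is a block. This completes the proof of Theorem \ref{T:main}. \qed

\end{document}
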